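\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Ft}{\mathfrak{t}}
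\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Eu}{\mathfrak{Eu}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sIE}{\mathsf{IE}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\pH}{{}^{\mathrm p}\mathrm{H}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\cBPS}{\mathcal{BPS}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\Lag}{\mathrm{Lag}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\cms}{/\!\!/}

\title{BPS sheaves and intersection cohomology of symplectic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

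\begin{document}

\begin{abstract}
We determine the BPS sheaf of a $0$-shifted symplectic stack with a good moduli space. It is a sum of intersection complexes with coefficients in local systems of Lagrangian cycles, which are cut out by the vanishing of restriction morphisms. Under a numerical hypothesis, only the strata with toral stabilizers contribute, and the direct image of the dualizing complex is built from intersection complexes and Lie elements of hyperplane arrangements. The hypothesis holds for $G$-local systems and $G$-Higgs bundles in genus at least two, for every connected reductive group $G$. We deduce a closed formula for the intersection E-polynomial of the $G$-character variety of a surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Donaldson--Thomas theory of symplectic stacks}
Let $\FM$ be a $0$-shifted symplectic stack of virtual dimension $d$, with a good moduli space $p\colon\FM\to\CM$. The main examples are Hamiltonian reductions $\mu^{-1}(0)/G$ of symplectic representations, and the stacks of $G$-local systems and of semistable $G$-Higgs bundles on a curve. Up to a shift, the Borel--Moore homology of $\FM$ is the cohomology of
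\[
 \CK_{\FM}\coloneqq p_*\mathbb{D}\Q_{\FM}\otimes\LL^{d/2}.
\]
The cohomological integrality theorems of \cite{He1,BDIKP,HK} show that this complex is pure, and rebuild it by parabolic induction from \emph{BPS sheaves}. They do not say what these sheaves are. For a smooth symmetric stack, the BPS sheaf is either zero or the intersection complex of the moduli space. For a symplectic stack it is defined through vanishing cycles, and it usually has further summands. As long as these are unknown, integrality does not compute the intersection cohomology of $\CM$.

The explicit determination of these BPS sheaves is posed as a problem in the introduction of \cite{BDIKP}. It also motivates Hennecart's paper \cite{He2}, which constructs restriction morphisms, proves a Mackey formula for them, and suggests that they should detect BPS cohomology. We prove that they do. We then use them to describe the BPS sheaf of an arbitrary symplectic stack, and to compute intersection cohomology for arbitrary reductive groups.

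\subsection{Previously known cases}

\subsubsection{$2$-Calabi--Yau categories}
For moduli of objects in $2$-Calabi--Yau categories, the problem was solved by Davison, Hennecart and Schlegel Mejia \cite{DHS1,DHS2}. The BPS sheaves form the positive half of a generalized Kac--Moody Lie algebra. For totally negative categories, such as local systems in genus at least two, this is the free Lie algebra on the intersection complexes. Their proofs use the theory of quivers, and the stabilizers of closed points are products of general linear groups.

\subsubsection{Tori}
The intersection cohomology of Hamiltonian reductions by tori was computed by Proudfoot and Webster \cite{PW} in terms of hyperplane arrangements.

\subsubsection{Character varieties}
The points of character stacks over finite fields are counted in \cite{HRV} for $\mathrm{GL}_n$ and in \cite{BK} for groups with connected centre. Intersection E-polynomials of the singular character varieties were computed by Mauri in rank two \cite{Mau}, and follow from \cite{DHS1} for $\mathrm{GL}_n$. In genus at least two we know of no earlier formula outside type A.

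\subsection{Main results}

\subsubsection{Restriction and BPS cohomology}
Let $E$ be a symplectic representation of a connected reductive group $G$, and let $\CH(G,E)$ be the equivariant Borel--Moore homology of $\mu^{-1}(0)$. The roots of $G$ and the weights of $E$ define a hyperplane arrangement, whose smallest flat we call $F_0$. Each flat $F$ gives a pair $(G^F,E^F)$ and a restriction morphism $\Res_F\colon\CH(G,E)\to\CH(G^F,E^F)$. After dividing $G$ by a central torus, one may assume $F_0=0$.

\begin{theorem}[= Theorem~\ref{thm:res}]
\label{thm:intro-res}
Assume $F_0=0$. The BPS cohomology is the common kernel of the morphisms $\Res_F$ for $F\neq0$. It is also the largest finite-dimensional $\HO^*_G(\mathrm{pt})$-submodule of $\CH(G,E)$.
\end{theorem}

\subsubsection{The BPS sheaf}
Let $\Lambda\subset\mu^{-1}(0)$ be the nullcone. A \emph{Lagrangian cycle} is a rational combination of components of $\Lambda$ of dimension $\frac12\dim E$. It has an equivariant multiplicity along each component of $\Lambda\cap E^F$ of dimension $\frac12\dim E^F$. We call the cycle \emph{primitive} if these multiplicities vanish for all $F\neq F_0$, and we write $\Prim(G,E)$ for the space of primitive cycles.

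For a closed point $x$ of $\FM$, let $G_x$ be its stabilizer, $H_x$ the neutral component of $G_x$, and $N_x$ the $H_x$-moving part of the tangent space. We stratify $\CM$ by the dimension of $G_x$.

\begin{theorem}[= Theorem~\ref{thm:general} and Proposition~\ref{prop:constant}]
For every symplectic stack,
\[
 \cBPS_{\CM}\cong\bigoplus_S\IC(S,\CP_S),
\]
where $\CP_S$ is a local system with finite monodromy and general fibre $\Prim(H_x,N_x)^{G_x}$. The sum runs over the strata on which the smallest flat of $(H_x,N_x)$ has dimension equal to the central rank of $\FM$. Moreover, $\dim\Prim(G,E)$ is the value at $q=0$ of a normalized E-series of $\mu^{-1}(0)/G$.
\end{theorem}

\subsubsection{Hyperbolic stacks}
For an element $\xi$ of a reductive Lie algebra, let $u(\xi)$ be the largest dimension of a unipotent subgroup of its centralizer. We call $\FM$ \emph{hyperbolic} if, whenever $H_x$ is not a torus,
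\[
 \dim\ker(\xi\colon N_x\to N_x)>2u(\xi)\qquad\text{for all $\xi$ in the Lie algebra of $H_x$.}
\]
A linear combination of chambers of a hyperplane arrangement is a \emph{Lie element} if, for each flat $F\neq F_0$, it becomes zero when one keeps only the hyperplanes containing $F$.

\begin{theorem}[= Theorem~\ref{thm:hyperbolic}]
If $\FM$ is hyperbolic, the supports of $\CK_\FM$ are closures of strata on which $H_x$ is a torus. For a quotient stack, the multiplicities of these supports in $\CK_\FM$ and in $\cBPS_\CM$, together with their monodromy, are given by Lie elements of the arrangement of weights of $N_x$.
\end{theorem}

\subsubsection{Character varieties and Higgs bundles}
Fix a genus $g\geq2$ and a connected reductive group $G$ with Weyl group $\W$ and centre of dimension $c$. Let $\FM_G\to\CM_G$ be the stack of $G$-local systems, or of semistable $G$-Higgs bundles with vanishing rational Chern classes. For a Levi subgroup $L$, let $\imath_L\colon\CM_L\to\CM_G$ be the natural finite map. Let $\Lie(G,L)$ be the space of rational combinations of parabolic subgroups with Levi factor $L$ that are killed by $P\mapsto P\cap L'$ for every Levi subgroup $L\subset L'\subsetneq G$.

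\begin{theorem}[= Theorems~\ref{thm:curve} and~\ref{thm:formula}]
We have
\[
 \cBPS_{\CM_G}\cong\bigoplus_{L}\bigl(\imath_{L*}\IC_{\CM_L}\otimes\Lie(G,L)\bigr)^{N_G(L)/L},
\]
where $L$ runs over the conjugacy classes of Levi subgroups. The intersection E-polynomial of $\CM_G$ is
\[
 \sIE(\CM_G)=\frac{(-1)^cq^{(g-1)\dim G+c}}{|\W|}\sum_{w\in\W}\ \sum_{F'\subset F}\sm_w(F',F)\det(q^{-1}-w\mid F')\,\sZ(F,w).
\]
Here $F'\subset F$ are $w$-stable flats of the root arrangement, $\sm_w$ is the M\"obius function of the poset of such flats, and $\sZ(F,w)$ is the normalized E-series of the stack $\FM_{G^F}$ twisted by $w$.
\end{theorem}

For local systems, $\sZ(F,w)$ is a sum of powers of character degrees of a finite reductive group. When $G$ has connected centre, the formula reduces to the degrees of unipotent characters, and it shows that $\sIE(\CM_G)$ is palindromic (Corollary~\ref{cor:betti}). For every $G$ we also obtain the intersection Betti numbers of the Hamiltonian reduction of $\Fg^{2g}$, which is the local model of the character variety at the trivial representation (Corollary~\ref{cor:additive}).

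\subsection{Connection to other works}
Our main input is the BPS decomposition for linear models \cite{He1,BDIKP,HK}, recalled as Theorem~\ref{thm:input}. We do not use \cite{DHS1,DHS2}. For $G=\mathrm{GL}_n$, the first formula above recovers the sheaf underlying the free Lie algebra of \cite{DHS1}.

For quivers and for sheaves on surfaces, BPS cohomology is described as a space of primitive elements in \cite{DHKSV,DH}; see also \cite{JN} for a description inside shuffle algebras. Theorem~\ref{thm:intro-res} is a counterpart for arbitrary groups. Its proof separates eigenvalues as in Davison's support lemma \cite{Dav3}.

Reading multiplicities from components of fibres goes back to Borho and MacPherson \cite{BM}, and to \cite{Dav2} for preprojective algebras. The multiplicities that define primitive cycles are close to the Lagrangian residues of \cite{MO}. The constant term formula is modelled on the work on Kac's conjecture in \cite{CBV,Hau}. Lie elements of an arrangement, and the content of Lemmas~\ref{lem:lie} and~\ref{lem:character}, belong to the theory developed in \cite{AM}. We include the short proofs that we need.

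\subsection{Further directions}
Two questions remain open. First, we give no presentation by generators and relations for stacks that are not hyperbolic. The examples in \S\ref{sec:nonhyp} show some of the new classes that occur. Second, Theorem~\ref{thm:formula} reduces the individual intersection Betti numbers of $\CM_G$ to the E-series of Higgs stacks, but we do not evaluate those series.

\subsection{Organization of the paper}
In \S\ref{sec:prelim} we recall the BPS decomposition and the local structure of symplectic stacks. We study restriction morphisms and primitive cycles in \S\ref{sec:res}, and describe the BPS sheaf in \S\ref{sec:general}. Reductions by tori are treated in \S\ref{sec:torus}, and hyperbolic stacks in \S\ref{sec:hyperbolic}. The applications to curves are in \S\ref{sec:curves}, and \S\ref{sec:examples} contains examples.

\subsection{Conventions and notations}
\begin{enumerate}
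\item We work over $\CC$, with rational coefficients and mixed Hodge modules. Sheaves on a derived stack are sheaves on its classical truncation. We put $\LL=\Q(-1)[-2]$ and write $\pH^i$ for perverse cohomology.
\item Intersection complexes are normalized to be perverse of weight zero. For a reducible variety we take the sum over the components. We write $\IC(S,\mathcal E)$ for the intermediate extension of a (possibly graded) local system $\mathcal E$ on a dense open subset of $S$.
\item If $A$ is a torus with real cocharacter space $F$, we write $\Q[F]=\HO^*_A(\mathrm{pt})$. Linear forms have degree two. Equivariant Euler classes are denoted by $\Eu$.
\item The E-series of $X$ is $\sE(X)=\sum_{i,k}(-1)^i\dim\mathrm{Gr}^W_k\HO^i_{\mathrm c}(X)\,q^{k/2}$. For connected $G$ one has $\sE(X/G)=\sE(X)/\sE(G)$, expanded in $q^{-1/2}$. We define $\sIE(X)$ in the same way from compactly supported intersection cohomology, placed in degrees $0,\dots,2\dim X$. Replacing dimensions by traces of an automorphism $w$ gives $\sE(X;w)$ and $\sIE(X;w)$.
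\item If $\xi$ is an endomorphism of $E$, then $E^\xi$ is its kernel.
\end{enumerate}

\section{Symplectic stacks and the BPS decomposition}
\label{sec:prelim}

\subsection{Linear models}
Let $E$ be a symplectic representation of a reductive group $G$, with moment map $\mu(v)(\xi)=\frac12\omega(\xi v,v)$. We put $Y=\mu^{-1}(0)$. Let $\FM(G,E)$ be the derived Hamiltonian reduction. Its virtual dimension is $\dim E-2\dim G$ and its good moduli space is $\CM(G,E)=Y\cms G$. We write $\CK(G,E)$ for the complex $\CK_{\FM(G,E)}$, and $\Lambda\subset Y$ for the fibre over $0\in\CM(G,E)$. We set
\[
 \CH^i(G,E)\coloneqq\HO^{\mathrm{BM},G}_{\dim E-i}(Y),\qquad
 \CH^i_{\nil}(G,E)\coloneqq\HO^{\mathrm{BM},G}_{\dim E-i}(\Lambda),
\]
where an invariant subvariety of dimension $k$ has its class in $\HO^{\mathrm{BM},G}_{2k}$. Thus $\CH(G,E)$ is the cohomology of $\CK(G,E)$. By base change, $\CH_\nil(G,E)$ is its costalk at $0$. Since dilations contract $\CM(G,E)$ to $0$, the space $\CH(G,E)$ is also its stalk at $0$.

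Assume that $G$ is connected, with maximal torus $T$ and Weyl group $\W$. As in \cite{He2}, a \emph{flat} is an intersection in $\Ft_{\mathbf R}$ of kernels of roots of $G$ and weights of $E$. The smallest flat is $F_0$, and we put $c(G,E)=\dim F_0$. To a flat $F$ we attach the subtorus $A_F\subset T$ with Lie algebra $\Fa_F=F\otimes\CC$, its centralizer $G^F$ and its fixed space $E^F$. We write $\W^F$ for the Weyl group of $G^F$, and $\W_F=\mathrm{Stab}_\W(F)/\W^F$.

The flats of $(G^F,E^F)$ are the flats containing $F$. The map $\imath_F\colon\CM(G^F,E^F)\to\CM(G,E)$ is finite \cite{Lun}. The zero fibre and the nullcone of $(G^F,E^F)$ are $Y\cap E^F$ and $\Lambda\cap E^F$. Choose characters of $G^F$ that restrict to a basis of $F^*$. They give an isomorphism
\begin{equation}
\label{eq:split}
 \CH(G^F,E^F)\cong\CH(G^F/A_F,E^F)\otimes\Q[F],
\end{equation}
and likewise for $\CH_\nil$.

\subsection{The BPS decomposition}
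Let $f(v,\xi)=\mu(v)(\xi)$. Let $\widetilde\CK$ be the direct image of $\varphi_f\Q\otimes\LL^{-\dim E/2}$ from $(E\times\Fg)/G$ to $(E\times\Fg)\cms G$. By dimensional reduction \cite[Theorem~A.1]{Dav1}, the direct image of $\widetilde\CK$ to $E\cms G$ is $\CK(G,E)$, compatibly with the action of $\HO_G^*(\mathrm{pt})$.

\begin{theorem}[\cite{He1,BDIKP,HK}]
\label{thm:input}
Let $G$ be connected. For each flat $F$ there is a $\W_F$-equivariant pure Hodge module $\cBPS_F$ of weight zero on $\CM(G^F,E^F)$, such that
\begin{equation}
\label{eq:3d}
 \widetilde\CK\cong\bigoplus_{F\bmod\W}\Bigl(\tilde\imath_{F*}(\cBPS_F\boxtimes\Q_{\Fa_F})\otimes\Q[F]\Bigr)^{\W_F}.
\end{equation}
Here $\tilde\imath_F\colon\CM(G^F,E^F)\times\Fa_F\to(E\times\Fg)\cms G$ is the natural map. The Hodge module $\cBPS_F$ is the BPS sheaf of $(G^F,E^F)$, and also that of $(G^F/A_F,E^F)$. Consequently,
\begin{equation}
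\label{eq:2d}
 \CK(G,E)\cong\bigoplus_{F\bmod\W}\bigl(\imath_{F*}\cBPS_F\otimes\Q[F]\bigr)^{\W_F}.
\end{equation}
\end{theorem}

This is obtained by applying $\varphi_f$ to \cite[Theorem~1.5]{HK} for the representation $E\oplus\Fg$, and using the support lemma and the purity theorem of \cite[\S1.1.4]{He1}. We have absorbed the sign characters into the equivariant structures, as they will play no role.

We write $\cBPS(G,E)=\cBPS_{F_0}$, and $\BPS(G,E)\subset\CH(G,E)$ for its cohomology. By \eqref{eq:2d}, the complex $\CK(G,E)$ is pure and lies in nonnegative perverse degrees. The space $\CH^i(G,E)$ is pure of weight $i$, because it is both the cohomology and a stalk of a pure complex.

\subsection{Symplectic stacks}
\label{sec:charts}
A \emph{symplectic stack} is a connected $0$-shifted symplectic derived Artin stack $\FM$ of finite type \cite{PTVV}, with affine diagonal and a good moduli space $p\colon\FM\to\CM$. Disconnected stacks are treated one component at a time.

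At a closed point $x$, the degree zero cohomology $E_x$ of the tangent complex is a symplectic representation of $G_x$. We put $H_x=G_x^\circ$, write $E_x=E_x^{H_x}\oplus N_x$, and set $c_x=c(H_x,N_x)$.

\begin{proposition}
\'Etale locally on the good moduli spaces, $(\FM,x)$ is isomorphic to $(\FM(G_x,E_x),0)$.
\end{proposition}
\begin{proof}
By Park's structure theorem \cite[\S4.1]{Park}, the stack $\FM$ is, \'etale locally on $\CM$, the derived Hamiltonian reduction of a smooth affine symplectic $G_x$-variety $U$, with $x$ corresponding to a fixed point. The equivariant formal Darboux theorem identifies the completion of $U$ at this point with that of $E_x$. It identifies the moment maps too, as both vanish at the fixed point.

The equivariant maps $\phi\colon U\to E_x$ form a finite module over $\CC[U]^{G_x}$. So Artin approximation on $U\cms G_x$ applies to the equation $\mu\circ\phi=\mu_U$. It gives a solution, on an \'etale neighbourhood, which is \'etale at the fixed point. Luna's fundamental lemma makes this solution strongly \'etale after shrinking.
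\end{proof}

We call such a local isomorphism a \emph{chart} at $x$. Let $\varpi\colon\CM(H_x,E_x)\to\CM(G_x,E_x)$ be the quotient by $\pi_0(G_x)$. In a chart,
\begin{equation}
\label{eq:chart}
 \CK_\FM=\Bigl(\varpi_*\bigl(\IC_{E_x^{H_x}}\boxtimes\CK(H_x,N_x)\bigr)\Bigr)^{\pi_0(G_x)}.
\end{equation}
Thus $\CK_\FM$ is pure, and it is a direct sum of shifted simple Hodge modules.

Let $c$ be the central rank of $\FM$ \cite{BDIKP}. One has $c\leq c_x$ for all $x$. Consider the direct image of the Donaldson--Thomas sheaf of $\mathrm T^*[-1]\FM$ to its good moduli space. The \emph{BPS sheaf} $\cBPS_\CM\subset\pH^0(\CK_\FM)$ is obtained from its $c$-th perverse cohomology by dimensional reduction \cite{BDIKP,HK,Kin}. This construction is \'etale local, and we only use its description in charts. If $c_x=c$, the sheaf $\cBPS_\CM$ is given by \eqref{eq:chart} with $\cBPS(H_x,N_x)$ in place of $\CK(H_x,N_x)$. If $c_x>c$, it vanishes near $p(x)$.

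\section{The restriction morphisms}
\label{sec:res}
In this section $G$ is connected, and we drop $(G,E)$ from the notation when possible.

\subsection{BPS cohomology as a kernel}
We view $\CH$ and $\CH_\nil$ as the equivariant cohomology of $E$ with supports in $Y$ and in $\Lambda$. Pullback along $E^F/G^F\to E/G$ defines
\[
 \Res_F\colon\CH(G,E)\to\CH(G^F,E^F),\qquad \Res_F\colon\CH_\nil(G,E)\to\CH_\nil(G^F,E^F).
\]
These maps are $\HO_G^*(\mathrm{pt})$-linear and transitive, and they commute with $\CH_\nil\to\CH$. They are Borel--Moore analogues of the restriction morphisms of \cite{He2}. We omit the Euler class factors used there, which would not change the kernels. Let $\Fm\subset\HO^*_G(\mathrm{pt})$ be the augmentation ideal.

\begin{theorem}
\label{thm:res}
Assume $F_0=0$. For $z\in\CH$, the following are equivalent:
\begin{enumerate}
\item $z\in\BPS$;
\item $z$ is killed by a power of $\Fm$;
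\item $\Res_F(z)=0$ for every flat $F\neq0$.
\end{enumerate}
\end{theorem}
\begin{proof}
For each flat $F\neq0$, choose a character $u_F\in\HO^2_{G^F}(\mathrm{pt})$ that is nonzero on $F$. The ring $\HO^*_{G^F}(\mathrm{pt})$ is finite over $\HO^*_G(\mathrm{pt})$, so a power of $u_F$ lies in the ideal generated by $\Fm$. Hence an $\HO^*_{G^F}(\mathrm{pt})$-module on which $u_F$ acts injectively has no nonzero element killed by a power of $\Fm$.

\emph{(1) implies (2).} Let $\chi\colon(E\times\Fg)\cms G\to\Ft/\W$ be the projection. Consider the $\HO^*_G(\mathrm{pt})$-linear map
\[
 \sigma\colon\CH=\HO^*(\Ft/\W,\chi_*\widetilde\CK)\longrightarrow\prod_{s\neq0}\HO^*\bigl((\chi_*\widetilde\CK)_s\bigr).
\]
Apply $\chi_*$ to \eqref{eq:3d}. The term $F=0$ is supported at the origin. A term with $F\neq0$ is a summand of the direct image of a constant complex under the finite map $\Fa_F\to\Ft/\W$. Its cohomology therefore injects into its stalk at the image of any nonzero point of $\Fa_F$. Thus $\ker\sigma=\BPS$. In particular $\BPS$ is a graded submodule. It is finite-dimensional, so it is killed by a power of $\Fm$.

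\emph{(2) implies (1).} Fix $s\in\Ft\smallsetminus\{0\}$, and let $F$ be the smallest flat with $s\in\Fa_F$. Then $G^F$ is the centralizer of $s$, and $E^F=E^s$. The preimage in $\Fg$ of a small analytic neighbourhood of the image of $s$ is $G\times^{G^F}\mathcal U$, where $\mathcal U$ is an invariant neighbourhood of $s$ in $\Fg^F$ whose elements act invertibly on $E/E^F$. The stalk at $s$ is the colimit of the groups $\HO^*_{G^F}(E\times\mathcal U,\varphi_f\Q)$, up to a shift.

A critical point $(v,\xi)$ of $f$ satisfies $\xi v=0$. So the shifted perverse sheaf $\varphi_f\Q$ is supported on $E^F\times\mathcal U$. The connected group $A_F$ acts trivially there, so this sheaf descends to a $G^F/A_F$-equivariant one. By Leray--Hirsch its cohomology is free over $\Q[u_F]$. Hence $u_F$ acts injectively on the stalk. It follows that an element satisfying (2) lies in $\ker\sigma=\BPS$.

\emph{(2) implies (3).} By \eqref{eq:split}, $u_F$ acts injectively on $\CH(G^F,E^F)$.

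\emph{(3) implies (2).} The pushforward of $\Res_F(z)$ along $Y\cap E^F\subset Y$ is $\Eu(E/E^F)\,z$. So the image of $z$ in $T$-equivariant homology is killed by all the polynomials $\Eu(E/E^F)$ with $F\neq0$. These have no common zero $s\neq0$, as one sees by taking $F$ minimal with $s\in\Fa_F$. By the Nullstellensatz, the image of $z$ is killed by a power of $\Fm$. Since $\CH$ injects into $T$-equivariant homology, so is $z$.
\end{proof}

For arbitrary $F_0$, we apply the theorem to $G/A_{F_0}$ and use \eqref{eq:split} to obtain
\begin{equation}
\label{eq:kernel}
 \bigcap_{F\neq F_0}\ker\Res_F=\BPS\otimes\Q[F_0].
\end{equation}

\subsection{Lagrangian cycles}
Let $\Lag(G,E)$ be the vector space with basis the irreducible components of $\Lambda$ of dimension $\frac12\dim E$. (The variety $\Lambda$ is isotropic, which explains the name but will not be used.) Put
\[
 \rR(G,E)\coloneqq\mathrm{Im}\bigl(\CH_\nil(G,E)\to\CH(G,E)\bigr).
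\]

\begin{lemma}
\label{lem:lag}
\begin{enumerate}
\item The graded space $\rR$ is the multiplicity space in $\CK$ of the skyscraper sheaf at $0$.
\item The space $\CH_\nil$ lies in degrees $\geq0$, and $\CH^0_\nil=\Lag$ maps isomorphically onto $\rR^0$.
\item The space $\BPS$ lies in degrees $\leq0$. Its degree zero part is the multiplicity space of the skyscraper sheaf in $\cBPS$, and it equals $\Lag\cap\BPS$.
\end{enumerate}
\end{lemma}
\begin{proof}
A simple perverse sheaf that is not supported at $0$ has its costalk at $0$ in positive degrees and its stalk in negative degrees. So the map from costalk to stalk vanishes in cohomology for such a sheaf. For a skyscraper sheaf it is an isomorphism. This gives (1).

The complex $\CK$ lies in nonnegative perverse degrees. So its costalk lies in degrees $\geq0$, and only skyscraper summands of $\pH^0(\CK)$ contribute in degree zero. It follows that $\dim\Lambda\leq\frac12\dim E$, and (2) holds. The same degree bounds, applied to the perverse direct summand $\cBPS$ of $\CK$, give (3).
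\end{proof}

Let $z\in\Lag(G,E)$. By \eqref{eq:split}, $\Res_F(z)$ lies in $\CH_\nil(G^F/A_F,E^F)\otimes\Q[F]$. We define
\[
 \mult_F(z)\in\Lag(G^F,E^F)\otimes\Q[F]
\]
as its component of degree zero in the first factor. This does not depend on the splitting, because it can be read off after restricting the equivariance to $A_F$. Its coefficients, divided by $\Eu(E/E^F)$, are the $A_F$-equivariant multiplicities of $z$ along the half-dimensional components of $\Lambda\cap E^F$.

\begin{definition}
The space of \emph{primitive} cycles is $\Prim(G,E)\coloneqq\bigcap_{F\neq F_0}\ker(\mult_F)\subset\Lag(G,E)$.
\end{definition}

\begin{theorem}
\label{thm:prim}
We have $\BPS^0(G,E)=\Prim(G,E)$.
\end{theorem}
\begin{proof}
Let $z\in\Lag$, and let $z_F$ be the image of $\Res_F(z)$ in $\CH(G^F/A_F,E^F)\otimes\Q[F]$. By Lemma~\ref{lem:lag}(2), the components of $z_F$ have nonnegative degree in the first factor, and the one of degree zero vanishes if and only if $\mult_F(z)=0$.

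If $z\in\BPS$, then $z_F=0$ for $F\neq F_0$ by \eqref{eq:kernel}, so $z$ is primitive. Conversely, suppose $z\notin\BPS$. By \eqref{eq:kernel} there is a flat $F\neq F_0$ with $z_F\neq0$, and we take it maximal. By transitivity, and by \eqref{eq:kernel} for $(G^F,E^F)$, we have $z_F\in\BPS(G^F/A_F,E^F)\otimes\Q[F]$. So the components of $z_F$ also have nonpositive degree in the first factor. They are therefore of degree zero, and $\mult_F(z)\neq0$.
\end{proof}

\subsection{A constant term formula}
Put $\sZ_{G,E}\coloneqq q^{\dim G-\frac12\dim E}\,\sE(Y)/\sE(G)$, a rational function of $q^{1/2}$.

\begin{proposition}
\label{prop:constant}
The function $(1-q^{-1})^{c(G,E)}\sZ_{G,E}$ is regular at $q=0$, and its value there is $\dim\Prim(G,E)$.
\end{proposition}
\begin{proof}
By purity, $\sZ_{G,E}$ expands to $\sum_i(-1)^i\dim\CH^i\,q^{-i/2}$. Hence \eqref{eq:2d} gives
\[
 \sZ_{G,E}=\sum_{F\bmod\W}\frac1{|\W_F|}\sum_{w\in\W_F}\frac{\sum_i(-1)^i\mathrm{tr}\bigl(w\mid\BPS^i(G^F,E^F)\bigr)q^{-i/2}}{\det(1-q^{-1}w\mid F)}.
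\]
The numerators are polynomials in $q^{1/2}$ by Lemma~\ref{lem:lag}(3). The function $\det(1-q^{-1}w\mid F)^{-1}$ vanishes to order $\dim F$ at $q=0$. After multiplication by $(1-q^{-1})^{\dim F_0}$, only the term $F=F_0$ survives at $q=0$. Its value is $\dim\BPS^0$, and we conclude by Theorem~\ref{thm:prim}.
\end{proof}

\section{The BPS sheaf of a symplectic stack}
\label{sec:general}

\subsection{Strata}
Let $\FM$ be a symplectic stack, and let $\CM_k\subset\CM$ be the image of the closed points whose stabilizer has dimension $k$. In a chart at such a point $x$, a vector has a stabilizer of dimension $k$ if and only if it lies in $E_x^{H_x}$. So $\CM_k$ is locally closed, and it is modelled on $E_x^{H_x}/\pi_0(G_x)$. Its connected components are therefore irreducible. We call them the \emph{strata} of $\CM$. The isomorphism class of $(H_x,N_x)$ is constant along a stratum $S$, and we write $c_S$ for the value of $c_x$ on it.

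\subsection{The decomposition}

\begin{theorem}
\label{thm:general}
There are isomorphisms
\[
 \CK_\FM\cong\bigoplus_S\IC(S,\CR_S),\qquad \cBPS_\CM\cong\bigoplus_{S\colon c_S=c}\IC(S,\CP_S),
\]
where $S$ runs over the strata. At a general point $p(x)$ of $S$:
\begin{enumerate}
\item the graded local system $\CR_S$ has fibre $\rR(H_x,N_x)^{G_x}$;
\item its degree zero part is the permutation local system on the $G_x$-orbits of components of dimension $\frac12\dim N_x$ of the nullcone of $(H_x,N_x)$;
\item $\CP_S\subset\CR_S^0$ is the local subsystem with fibre $\Prim(H_x,N_x)^{G_x}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $i_S$ be the inclusion of $S$, and let $\CK_S$ be the image of $\pH^*(i_S^!\CK_\FM)\to\pH^*(i_S^*\CK_\FM)$. If the support of a simple perverse sheaf is not contained in $\overline S$, then $i_S^!$ takes it to positive perverse degrees and $i_S^*$ to negative ones. So $\CK_S$ is the restriction to $S$ of the sum of those simple summands of $\CK_\FM$ whose support has its generic point in $S$.

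By \eqref{eq:chart} and Lemma~\ref{lem:lag}(1), in a chart at any point of $S$ we have
\begin{equation}
\label{eq:KS}
 \CK_S=\bigl(\varpi_*\IC_{E_x^{H_x}}\otimes\rR(H_x,N_x)\bigr)^{\pi_0(G_x)}.
\end{equation}
Since $\varpi$ is finite, every simple summand of this object has support equal to $S$. This gives the first isomorphism and (1).

By Lemma~\ref{lem:lag}(2), the degree zero part of $\CK_S$ is all of $\pH^0(i_S^!\CK_\FM)$. By base change, over a dense open subset of $S$ it is formed by the Borel--Moore homology, in the highest possible degree, of the fibres of $p$. The fibre over $p(x)$ is the quotient by $G_x$ of the nullcone of $(H_x,N_x)$. This gives (2).

Finally, $\cBPS_\CM$ is a subobject of the semisimple object $\bigoplus_S\IC(S,\CR^0_S)$, so it is given by local subsystems of the $\CR^0_S$. Their fibres are computed by the description in \S\ref{sec:charts}, Lemma~\ref{lem:lag}(3) and Theorem~\ref{thm:prim}.
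\end{proof}

\section{Hamiltonian reductions by tori}
\label{sec:torus}
Let $A$ be a torus and $N$ a symplectic representation with $N^A=0$. We write $\Q[\Fa]=\HO_A^*(\mathrm{pt})$.

\subsection{Lie elements}
For a flat $F$ of $(A,N)$, let $\Ch_F$ be the set of chambers of the arrangement formed by the weight hyperplanes that contain $F$. Put $\Ch=\Ch_{F_0}$. For $F'\subset F$, let $r_F\colon\Q[\Ch_{F'}]\to\Q[\Ch_F]$ send a chamber to the chamber containing it. We define
\[
 \Lie_F\coloneqq\{v\in\Q[\Ch_F]\mid r_{F'}(v)=0\text{ for all flats }F'\supsetneq F\}.
\]
Choose a cell $D_F$ of the arrangement which is open in $F$. For $C\in\Ch_F$, let $j_F(C)\in\Ch$ be the Tits product of $D_F$ and $C$. It lies on the same side as $C$ of the hyperplanes containing $F$, and on the same side as $D_F$ of the others. The first part of the next lemma is a combinatorial form of the Mackey formula.

\begin{lemma}
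\label{lem:lie}
\begin{enumerate}
\item We have $r_Fj_F=\mathrm{id}$, and $r_{F'}j_F(\Lie_F)=0$ unless $F'\subset F$.
\item The subspaces $j_F(\Lie_F)$ span $\Q[\Ch]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first identity is clear. The chamber $r_{F'}j_F(C)$ depends only on the position of $C$ relative to the hyperplanes containing both $F$ and $F'$. So $r_{F'}j_F$ factors through $r_{F''}$, where $F''$ is the smallest flat containing $F$ and $F'$. If $F'\not\subset F$, then $F''\supsetneq F$. This proves (1).

For (2), let $v\neq0$ and $\Sigma(v)=\{F\mid r_F(v)\neq0\}$. This set is nonempty and stable under passing to smaller flats. If $F$ is maximal in it, then $r_F(v)\in\Lie_F$. By (1), $\Sigma(v-j_Fr_F(v))\subset\Sigma(v)\smallsetminus\{F\}$. We conclude by induction on $|\Sigma(v)|$.
\end{proof}

\subsection{The multiplicity space}
For $C\in\Ch$, let $N^{C>0}$ be the sum of the weight spaces whose weight is positive on $C$. Put
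\[
 \varepsilon(C,C')=(-1)^{\dim(N^{C>0}\cap N^{C'<0})}.
\]
Since $N$ is self-dual, this sign is a product over the hyperplanes separating $C$ from $C'$. Hence $\varepsilon(C,C')\varepsilon(C',C'')=\varepsilon(C,C'')$.

Fix $C_0\in\Ch$. Let $\Gamma$ be a finite group acting on $A$ and preserving the weights of $N$ with their multiplicities. Then $\sgn(\gamma)=\varepsilon(\gamma C_0,C_0)$ is a character of $\Gamma$.

\begin{proposition}
\label{prop:torus}
The classes $[N^{C>0}]$, for $C\in\Ch$, form a basis of $\Lag(A,N)$ and generate the $\Q[\Fa]$-module $\rR(A,N)$. The rule $\gamma(a[N^{C>0}])=\gamma(a)[N^{\gamma C>0}]$ defines an action of $\Gamma$ on $\rR(A,N)$. As graded representations of $\Gamma$,
\[
 \rR(A,N)\cong\sgn\otimes\bigoplus_F\Q[F]\otimes\Lie_F,\qquad\Prim(A,N)\cong\sgn\otimes\Lie_{F_0}.
\]
\end{proposition}
\begin{proof}
\emph{Generation.} The map $\mu$ is $A$-invariant, so it vanishes on each $N^{C>0}$. By the Hilbert--Mumford criterion, $\Lambda$ is the union of these subspaces. They are distinct and half-dimensional, so they give a basis of $\Lag(A,N)$.

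The map $\bigsqcup_CN^{C>0}\to\Lambda$ is proper and surjective. The associated pushforward is therefore onto the lowest weight part of each equivariant Borel--Moore homology group of $\Lambda$. Since $\CH(A,N)$ is pure and morphisms of mixed Hodge structures are strict, these lowest weight parts surject onto $\rR(A,N)$. This proves generation.

\emph{Restriction.} Put $e(C)=\varepsilon(C,C_0)[N^{C>0}]$, and extend $e$ linearly. Define $e$ on $\Q[\Ch_F]$ in the same way, using $N^F$ and the base chamber $r_F(C_0)$. By the excess intersection formula,
\[
 \Res_F[N^{C>0}]=\Eu\bigl((N/N^F)^{C<0}\bigr)\,[(N^F)^{C>0}].
\]
Let $\Delta_F=\Eu((N/N^F)^{C_0<0})$, which does not vanish identically on $F$. Passing from $C_0$ to $C$ replaces some weights by their opposites, and the signs in $e$ compensate for this. Therefore
\begin{equation}
\label{eq:torusres}
 \Res_F\,e(C)=\Delta_F\,e(r_FC).
\end{equation}
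It follows that $\Prim(A,N)=e(\Lie_{F_0})$, and likewise $\Prim(A,N^F)=e(\Lie_F)$.

\emph{A surjection onto $\rR(A,N)$.} Let $I_F\subset\Q[\Fa]$ be the ideal of $F$, and let $v\in\Lie_F$. By Theorem~\ref{thm:prim}, $e(v)$ lies in $\BPS^0(A/A_F,N^F)$. BPS cohomology is a submodule by Theorem~\ref{thm:res}, and it lies in degrees $\leq0$. So $I_F\,e(v)=0$ in $\CH(A,N^F)$.

We have $(Y\cap N^F)\times N^{D_F>0}\subset Y$. Taking the product with $N^{D_F>0}$ and pushing forward gives a $\Q[\Fa]$-linear map $\CH(A,N^F)\to\CH(A,N)$. It sends $e(C)$ to $\pm e(j_FC)$, with a sign independent of $C$. So $I_F$ kills $e(j_Fv)$, and we obtain a map
\[
 \Theta\colon\bigoplus_F\Q[F]\otimes\Lie_F\to\rR(A,N),\qquad a\otimes v\mapsto a\,e(j_Fv).
\]
It is surjective by generation and Lemma~\ref{lem:lie}(2).

\emph{Injectivity.} Generation for $(A/A_F,N^F)$ and \eqref{eq:split} give $\rR(A,N^F)/I_F\cong\Q[F]\otimes\Q[\Ch_F]$. Apply $\Res_F$, reduce modulo $I_F$ and divide by $\Delta_F$. By \eqref{eq:torusres}, this defines a map
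\[
 \rho_F\colon\rR(A,N)\to\Q[F]\otimes\Q[\Ch_F],\qquad a\,e(C)\mapsto a|_F\otimes r_F(C).
\]
By Lemma~\ref{lem:lie}(1), the restriction of $\rho_{F'}\Theta$ to the summand indexed by $F$ is zero unless $F'\subset F$, and it is the inclusion when $F'=F$. This triangularity shows that $\Theta$ is bijective and that $\rho=(\rho_F)_F$ is injective.

\emph{Equivariance.} On $\Q[\Fa]\otimes\Lag(A,N)$ we have $\gamma e(C)=\sgn(\gamma)e(\gamma C)$. So the map that $\rho$ induces on this space is equivariant up to $\sgn$. Its kernel is the kernel of the surjection onto $\rR(A,N)$, so the action descends.

The subspaces $\rR_k=\bigcap_{\dim F>k}\ker\rho_F$ are $\Gamma$-stable. By triangularity, $\rho$ identifies $\rR_k/\rR_{k-1}$ with $\sgn\otimes\bigoplus_{\dim F=k}\Q[F]\otimes\Lie_F$. This filtration splits because $\Gamma$ is finite.
\end{proof}

\section{Hyperbolic stacks}
\label{sec:hyperbolic}

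\subsection{A vanishing theorem}
Let $G$ be connected. Recall that $u(\xi)$ is the largest dimension of a unipotent subgroup of the centralizer of $\xi\in\Fg$.

\begin{lemma}
\label{lem:order}
The order of $\sZ_{G,E}$ at $q=0$ is at least $m\coloneqq\min_{\xi\in\Fg}\bigl(\frac12\dim E^\xi-u(\xi)\bigr)$.
\end{lemma}
\begin{proof}
Put $n=\dim E$. Let $U\subset G$ be a maximal unipotent subgroup and $\nu=\dim U$. Then $\sE(G)$ has order $\nu$ at $q=0$. Let $\Omega=\{f\neq0\}\subset E\times\Fg$. Projecting to $E$ gives
\begin{equation}
\label{eq:omega}
 \sE(\Omega)=(q-1)\,q^{\dim G-1}\bigl(q^n-\sE(Y)\bigr).
\end{equation}

We now project to $\Fg$. By Rosenlicht's theorem and Noetherian induction, $\Fg$ is a finite disjoint union of smooth $U$-stable subvarieties $Z$ with two properties. The rank $r$ of $\xi$ on $E$ is constant on $Z$. There is a geometric quotient $Z\to Z/U$ which is a topological fibre bundle. Its fibres are $U$-orbits, hence affine spaces, of some dimension $k$. We have $k\geq\nu-u(\xi)$ for all $\xi\in Z$.

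The fibre $\Omega_\xi$ is the nonvanishing locus of a quadratic form $Q$ of rank $r=n-\dim E^\xi$. It is empty if $r=0$. Otherwise
\[
 \Omega_\xi\cong\CC^{n-r}\times\bigl(\CC^*\times\{v\in\CC^r\mid Q(v)=1\}\bigr)/\pm1.
\]
Its compactly supported cohomology consists of $\Q(-n)$ and $\Q(1-n)$ and, if $r$ is even, of $\Q(\frac r2-n)$ and $\Q(1+\frac r2-n)$. A family of quadratic forms of constant rank is \'etale locally trivial with algebraic structure group, so the monodromy over $Z$ is finite.

The cohomology sheaves over $Z$ are thus extensions of sheaves $\mathcal E(-j)$, where $\mathcal E$ has finite monodromy and $j\geq n-\frac r2-1$. Such a local system $\mathcal E$ descends to $Z/U$, and
\[
 \HO^*_{\mathrm c}(Z,\mathcal E(-j))\cong\HO_{\mathrm c}^{*-2k}(Z/U,\mathcal E)(-j-k).
\]
The weights of $\HO^*_{\mathrm c}(Z/U,\mathcal E)$ are nonnegative, since $\mathcal E$ becomes trivial on a finite cover. Moreover $j+k\geq\frac n2-1+\nu+m$. Hence $\sE(\Omega)$ has order at least $\frac n2-1+\nu+m$.

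By \eqref{eq:omega}, $q^n-\sE(Y)$ has order at least $\frac n2+\nu+m-\dim G$. Taking $\xi=0$ shows that $m\leq\frac n2-\nu$, so this bound is at most $n$. It therefore holds for $\sE(Y)$ as well, and the lemma follows.
\end{proof}

\begin{theorem}
\label{thm:vanishing}
If $\dim E^\xi>2u(\xi)$ for all $\xi\in\Fg$, then $\rR(G,E)=0$.
\end{theorem}
\begin{proof}
Let $F$ be a flat and $\xi\in\Fg^F$. For general $a\in\Fa_F$, the element $\xi+a$ is invertible on $E/E^F$ and on $\Fg/\Fg^F$. So its kernel on $E$ and its centralizer in $\Fg$ are those of $\xi$ on $E^F$ and in $\Fg^F$. The pair $(G^F/A_F,E^F)$ therefore satisfies the hypothesis of the theorem, and its smallest flat is zero.

By Lemma~\ref{lem:order} and Proposition~\ref{prop:constant}, this pair has no nonzero primitive cycle. By Theorem~\ref{thm:prim} and Lemma~\ref{lem:lag}(3), no $\cBPS_F$ has a summand supported at $0$. The maps $\imath_F$ are finite, so by \eqref{eq:2d} the same holds for $\CK(G,E)$. We conclude by Lemma~\ref{lem:lag}(1).
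\end{proof}

\begin{definition}
A symplectic stack is \emph{hyperbolic} if, at each closed point $x$, either $H_x$ is a torus or $(H_x,N_x)$ satisfies the hypothesis of Theorem~\ref{thm:vanishing}.
\end{definition}

\begin{lemma}
\label{lem:three}
Let $\Fh_x'$ be the derived subalgebra of the Lie algebra of $H_x$. If the $H_x$-module $E_x$ contains three copies of $\Fh'_x$ for every closed point $x$, then $\FM$ is hyperbolic.
\end{lemma}
\begin{proof}
If $H_x$ is not a torus, then $(\Fh_x')^\xi\neq0$. So $\dim N_x^\xi\geq3\dim(\Fh_x')^\xi>2\dim(\Fh_x')^\xi\geq2u(\xi)$.
\end{proof}

\subsection{Toral strata}
By Theorems~\ref{thm:general} and~\ref{thm:vanishing}, only the strata on which $H_x$ is a torus contribute to $\CK_\FM$ when $\FM$ is hyperbolic. We call these strata \emph{toral}. It remains to find the monodromy along them.

Assume that the classical truncation of $\FM$ is $X/G$, with $G$ connected reductive and $X\to\CM$ a good quotient. For a subtorus $A\subset G$ with centralizer $L$, put $\CM_A=X^A\cms L$. By \cite{Lun}, the map $\imath_A\colon\CM_A\to\CM$ is finite, and a point of $X^A$ has a closed $L$-orbit if and only if it has a closed $G$-orbit. The closed orbits with $G_x^\circ=A$ form an open subset $\CM_A^\circ\subset\CM_A$.

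A \emph{toral pair} $(A,B)$ consists of a subtorus $A$ and a connected component $B$ of $\CM_A^\circ$. Let $\W_B$ be the stabilizer of $B$ in $N_G(A)/L$. In a chart, the restriction of $\imath_A$ to $B$ is the map $E_x^A/Z_{G_x}(A)\to E_x^A/G_x$ of finite quotients. So $B$ is irreducible and maps onto a stratum $S$, and the $A$-module $N_x$ is constant along $B$. We denote it by $N_B$.

An element of $G$ that sends one point with $G_x^\circ=A$ to another normalizes $A$. So the fibres of $B\to S$ are the $\W_B$-orbits, and the stabilizer in $\W_B$ of the class of $x$ is $G_x/Z_{G_x}(A)$. In this way, conjugacy classes of toral pairs correspond bijectively to toral strata.

\begin{theorem}
\label{thm:hyperbolic}
Let $\FM$ be a hyperbolic symplectic stack. Every support of $\CK_\FM$ is the closure of a toral stratum. If $\FM$ is a quotient stack as above, then
\begin{align*}
 \CK_\FM&\cong\bigoplus_{(A,B)}\Bigl(\imath_{A*}\IC_{\overline B}\otimes\sgn\otimes\bigoplus_F\Q[F]\otimes\Lie_F\Bigr)^{\W_B},\\
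 \cBPS_\CM&\cong\bigoplus_{(A,B)\colon\dim F_0=c}\bigl(\imath_{A*}\IC_{\overline B}\otimes\sgn\otimes\Lie_{F_0}\bigr)^{\W_B}.
\end{align*}
The sums run over conjugacy classes of toral pairs. The flats, signs and Lie elements are those of $(A,N_B)$.
\end{theorem}
\begin{proof}
The first assertion has been proved. Let $(A,B)$ be a toral pair with stratum $S$. We construct an isomorphism
\begin{equation}
\label{eq:canonical}
 \bigl(\imath_{A*}\IC_B\otimes\rR(A,N_B)\bigr)_{\W_B}\xrightarrow{\ \sim\ }\CK_S.
\end{equation}

Let $X_B\subset X^A$ be the preimage of $B$. For $C\in\Ch$, choose a general cocharacter $\lambda\in C$ of $A$, and let $P\subset G$ be its parabolic subgroup. Let $X_{B,C}$ be the part of the attractor of $\lambda$ in $X$ that lies over $X_B$. We have the induction diagram
\[
 B\longleftarrow X_{B,C}/P\longrightarrow p^{-1}(S).
\]
Attractors commute with strongly \'etale base change. So in a chart at $x\in X_B$, the middle term is, near the class of $x$,
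\[
 (E_x^A\times N_x^{C>0})/Z_{G_x}(A).
\]
It is thus smooth of dimension $\frac12(d+\dim B)$, and the right-hand map is finite. The direct image of $\Q$ under the left-hand map has cohomology sheaves $\Q_B\otimes\Q[\Fa]$, the identification being given by restriction to the classifying stack of $A$.

Proper pushforward therefore gives a morphism $\imath_{A*}\IC_B\otimes\Q[\Fa]\to\pH^*(i_S^!\CK_\FM)\to\CK_S$. Summing over $C$, we get
\[
 \Phi\colon\imath_{A*}\IC_B\otimes\Q[\Fa]\otimes\Q[\Ch]\longrightarrow\CK_S.
\]
In each degree both sides are shifted constructible sheaves, so $\Phi$ is determined by its stalks. By \eqref{eq:KS}, the stalk of $\CK_S$ at $p(x)$ is $\rR(A,N_x)^{G_x}$. On the summand of the source indexed by the class of $x$ in $B$, the chart shows that
\[
 \Phi(a\otimes C)=\sum_{\gamma\in G_x/Z_{G_x}(A)}\gamma\bigl(a\,[N_x^{C>0}]\bigr).
\]
This formula does not involve $\lambda$. It shows that $\Phi$ is $\W_B$-invariant, and that it factors through the quotient $\rR(A,N_B)$ of $\Q[\Fa]\otimes\Q[\Ch]$. So $\Phi$ induces a map \eqref{eq:canonical}. On stalks, this is the norm map from the coinvariants to the invariants of the finite group $G_x/Z_{G_x}(A)$ in $\rR(A,N_x)$. It is therefore an isomorphism, and it matches the subspaces of primitive cycles.

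Finite direct images commute with intermediate extension. The theorem now follows from Theorem~\ref{thm:general} and Proposition~\ref{prop:torus}.
\end{proof}

The isomorphism \eqref{eq:canonical} involves no choice, so it is equivariant for automorphisms of $(G,X)$. In degree zero it gives
\[
 \pH^0(\CK_\FM)\cong\bigoplus_{(A,B)}\bigl(\imath_{A*}\IC_{\overline B}\otimes\Q[\Ch]\bigr)^{\W_B}.
\]
This is the analogue for arbitrary groups of the free associative algebra of \cite{DHS1}.

\section{Character varieties and Higgs bundles}
\label{sec:curves}

\subsection{The decomposition}
Let $\Sigma$ be a smooth projective curve of genus $g\geq2$, and $G$ a connected reductive group with centre of dimension $c$. Let $X_G$ be one of the following:
\begin{enumerate}
\item[(a)] the representation scheme $\mathrm{Hom}(\pi_1(\Sigma),G)$;
\item[(b)] Simpson's scheme of framed semistable $G$-Higgs bundles with vanishing rational Chern classes \cite{Sim};
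\item[(c)] the scheme $\{(a_i,b_i)\in\Fg^{2g}\mid\sum_i[a_i,b_i]=0\}$.
\end{enumerate}
In each case, $X_G/G$ is the truncation of a $0$-shifted symplectic stack $\FM_G$ of virtual dimension $(2g-2)\dim G$, with good moduli space $\CM_G=X_G\cms G$. For a subtorus $A$ with centralizer $L$, we have $X_G^A=X_L$.

Let $x$ be a closed point, and let $\Fh$ be the Lie algebra of $H_x$. The $H_x$-equivariant Euler characteristic of the tangent complex at $x$ is $(2g-2)\Fg$. In cases (a) and (c) this complex is $\Fg\to\Fg^{2g}\to\Fg$, and in case (b) one applies Riemann--Roch to each isotypic component. Hence
\begin{equation}
\label{eq:slice}
 E_x\cong\Fg^{\oplus(2g-2)}\oplus\Fh^{\oplus2}\qquad\text{as $H_x$-modules.}
\end{equation}
By Lemma~\ref{lem:three}, the stack $\FM_G$ is hyperbolic. Also $c_x=c$ for all $x$, and every component has central rank $c$.

\begin{lemma}
\label{lem:dense}
Let $A\subset G$ be a subtorus with centralizer $L$. If $A\neq Z(L)^\circ$, then $\CM_A^\circ$ is empty. If $A=Z(L)^\circ$, then $\CM_A^\circ$ is dense in $\CM_L$.
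\end{lemma}
\begin{proof}
The first claim holds because $Z(L)$ acts trivially on $X_L$. Let $A=Z(L)^\circ$. The function $\dim G_x$ is upper semicontinuous on $\CM_L$, so it is locally constant on a dense open subset. Take $x\in X_L$ with closed orbit over this subset. In a chart at $x$, every vector of $Y\cap E_x^A$ with a closed $H_x$-orbit is then fixed by $H_x$.

The invariant symplectic form on $E_x$ is unique up to an equivariant automorphism. By \eqref{eq:slice}, we may thus take $E_x=\mathrm T^*(\Fg^{g-1}\oplus\Fh)$, and $Y$ contains a copy of $\Fg$. Choose a maximal compact subgroup $K\subset G$ containing one of $H_x$, which in turn contains that of $A$. By the Kempf--Ness criterion, the elements of the Lie algebra $\mathfrak k$ of $K$ have closed $H_x$-orbits. The space $\mathfrak k\cap\Fl$ spans $\Fl=\Fg^A$. So $H_x$ centralizes $\Fl$, and $H_x=A$.
\end{proof}

From now on, flats are those of the root arrangement of $G$. For flats $F'\subset F$, the roots of $G^{F'}$ cut out an arrangement in $F$. Its flats are the flats between $F'$ and $F$. Its set of chambers $\Ch(F',F)$ is the set of parabolic subgroups of $G^{F'}$ with Levi factor $G^F$. Let $\Lie(F',F)\subset\Q[\Ch(F',F)]$ be its space of Lie elements. In the notation of the introduction, $\Lie(F_0,F)=\Lie(G,G^F)$.

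\begin{theorem}
\label{thm:curve}
In each of the cases (a), (b), (c),
\begin{align*}
 \CK_{\FM_G}&\cong\Bigl(\bigoplus_{F'\subset F}\imath_{F*}\IC_{\CM_{G^F}}\otimes\Lie(F',F)\otimes\Q[F']\Bigr)^{\W},\\
 \cBPS_{\CM_G}&\cong\Bigl(\bigoplus_F\imath_{F*}\IC_{\CM_{G^F}}\otimes\Lie(F_0,F)\Bigr)^{\W}.
\end{align*}
\end{theorem}
\begin{proof}
We apply Theorem~\ref{thm:hyperbolic}. By Lemma~\ref{lem:dense}, every toral pair is conjugate to one with $A=A_F$, and the varieties $\overline B$ are then the irreducible components of $\CM_{G^F}$. By \eqref{eq:slice}, $N_B=(\Fg/\Fg^F)^{\oplus(2g-2)}$. So the arrangement is the one cut out by the roots. All weight multiplicities are even, so $\sgn$ is trivial.
\end{proof}

\subsection{The inversion formula}
For a flat $F$ and $w\in\W$ with $wF=F$, a lift of $w$ acts on $G^F$ and on $X_{G^F}$. Put
\[
 \sZ(F,w)=q^{-(g-1)\dim G^F}\sE(\FM_{G^F};w),\qquad
 \sI(F,w)=q^{-(g-1)\dim G^F-\dim F}\,\sIE(\CM_{G^F};w).
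\]
These depend only on the coset $w\W^F$. We write $\sI_G=\sI(F_0,1)=q^{-\dim\CM_G/2}\,\sIE(\CM_G)$.

For fixed $w$, we work in the incidence algebra of the poset of $w$-stable flats. Let $\zeta$ be its zeta function and $\sm=\sm_w=\zeta^{-1}$ its M\"obius function. Let $\epsilon$ and $\delta$ be the diagonal elements
\[
 \epsilon(F)=\det(-w\mid F)=(-1)^{\dim F^w},\qquad\delta(F)=\det(1-q^{-1}w\mid F),
\]
where $F^w$ is the fixed subspace. Then $\epsilon\delta(F)=\det(q^{-1}-w\mid F)$. Let $\ell(F',F)$ be the trace of $w$ on $\Lie(F',F)$.

\begin{lemma}
\label{lem:character}
We have $\ell=\epsilon\,\sm\,\epsilon$.
\end{lemma}
\begin{proof}
Let $h(F',F)$ be the number of fixed points of $w$ on $\Ch(F',F)$. The degree zero part of Proposition~\ref{prop:torus} gives $h=\zeta\ell$.

The $w$-stable cells of the arrangement in $F$ induce a partition of $F^w$. A stable cell that is open in a flat $F''$ meets $F^w$ in a nonempty convex open subset of $(F'')^w$. Taking Euler characteristics with compact support gives $\sum_{F'\subset F''\subset F}h(F',F'')\epsilon(F'')=\epsilon(F)$, that is, $h\epsilon\zeta=\zeta\epsilon$. Hence $\ell\epsilon\zeta=\epsilon$.
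\end{proof}

\begin{theorem}
\label{thm:formula}
In each of the cases (a), (b), (c),
\[
 \sI_G=\frac{(-1)^c}{|\W|}\sum_{w\in\W}\ \sum_{F'\subset F}\sm_w(F',F)\det(q^{-1}-w\mid F')\,\sZ(F,w),
\]
where $F'$ and $F$ run over the $w$-stable flats.
\end{theorem}
\begin{proof}
Let $k=(k_w)_w$ be a family of elements of the incidence algebras such that $k_w(F',F)$ depends only on $w|_F$. It acts on functions $\phi$ of pairs $(F,w\W^F)$ by
\[
 (k\cdot\phi)(F',w')=\frac1{|\W^{F'}|}\sum_{w\in w'\W^{F'}}\ \sum_{F\supseteq F',\ wF=F}k_w(F',F)\,\phi(F,w).
\]
The unit acts as the identity. We also have $k\cdot(k'\cdot\phi)=(kk')\cdot\phi$. Indeed, for $F'\subset F''$ the group $\W^{F''}$ lies in $\W^{F'}$ and fixes $F''$ pointwise, so the inner average is absorbed by the outer one.

Apply Theorem~\ref{thm:curve} to $G^{F'}$. On perverse cohomology, the decomposition is compatible with $w'$, by the equivariance of \eqref{eq:canonical} and Proposition~\ref{prop:torus}. Take Verdier duals, then compactly supported cohomology, then the trace of $w'$. The dual of $\Q[F'']$ contributes $\delta(F'')^{-1}$, and we obtain
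\[
 \sZ=(\zeta\delta^{-1}\ell)\cdot\sI.
\]
By Lemma~\ref{lem:character}, the inverse of $\zeta\delta^{-1}\ell$ is $\epsilon\zeta\epsilon\delta\sm$. We evaluate $\sI=(\epsilon\zeta\epsilon\delta\sm)\cdot\sZ$ at $(F_0,1)$ and use $\epsilon(F_0)=(-1)^c$.
\end{proof}

\subsection{Explicit formulas}
We evaluate $\sZ(F,w)$ by counting points. If the number of points of the $w$-twisted form of the stack over $\Fq$ is a fixed rational function of $q$, for all $q\equiv1$ modulo some integer, then this function is the twisted E-series. This is Katz's theorem \cite[Appendix]{HRV}; see \cite{LRV} for the twisted version.

Let $L_w$ be the group of $\Fq$-points of the form of $G^F$ twisted by $w$, and $\Fl_w$ its Lie algebra. Frobenius' formula in case (a), and the Fourier transform in case (c), give the normalized counts
\begin{equation}
\label{eq:counts}
 \text{(a)}\quad\sum_{\chi\in\mathrm{Irr}(L_w)}\Bigl(\frac{q^{-\dim G^F/2}\,|L_w|}{\chi(1)}\Bigr)^{2g-2},\qquad\qquad
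 \text{(c)}\quad\frac1{|L_w|}\sum_{\xi\in\Fl_w}q^{g\dim(\Fg^F)^\xi}.
\end{equation}

In both corollaries below, there is a function $\theta$ such that $\sZ(F,w')$ is the average over $w\in w'\W^F$ of $\sum_{F''\supseteq F}\theta(F'',w)$, the sum being over $w$-stable flats. Since $\sm\zeta=1$, Theorem~\ref{thm:formula} then becomes
\begin{equation}
\label{eq:theta}
 \sI_G=\frac{(-1)^c}{|\W|}\sum_w\sum_{F''}\det(q^{-1}-w\mid F'')\,\theta(F'',w).
\end{equation}

Let $T^\vee$ be the dual torus, of rank $r$, and $\Phi^\vee$ the dual root system. Consider the $w$-stable subsets $\Psi\subset\Phi^\vee$ with $\Psi=\Phi^\vee\cap\mathbf Z\Psi$, ordered by inclusion, with M\"obius function $\sm'_w$. Let $Z_\Psi\subset T^\vee$ be the common kernel of $\Psi$, and $F_\Psi$ the flat cut out by the corresponding roots of $G$. Let $H_{\Psi,w}$ be the finite reductive group with maximal torus $T^\vee$ and root system $\Psi$, twisted by $w$. Put
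\[
 \mathsf U(\Psi,w)=\sum_\rho\bigl(q^{-r/2}\,|H_{\Psi,w}|_{p'}/\rho(1)\bigr)^{2g-2}.
\]
Here $\rho$ runs over the unipotent characters of $H_{\Psi,w}$, and $|\cdot|_{p'}$ is the part of the order prime to $q$. The orders and degrees are known polynomials in $q$ \cite{Car}.

\begin{corollary}
\label{cor:betti}
If $G$ has connected centre, the character variety satisfies
\[
 \sI_G=\frac{(-1)^c}{|\W|}\sum_{w\in\W}\sum_{\Psi\subset\Psi'}\sm'_w(\Psi,\Psi')\,|\pi_0(Z_{\Psi'})^w|\,\det(q-w\mid F_{\Psi'})\det(q^{-1}-w\mid F_{\Psi'})\,\mathsf U(\Psi,w).
\]
In particular, $\sI_G(q^{-1})=\sI_G(q)$.
\end{corollary}
\begin{proof}
The Levi subgroups of $G$ have connected centre. By Lusztig's Jordan decomposition \cite[Theorem~4.23]{Lus}, the characters of $L_{w'}$ are indexed by a semisimple class $s$ of the dual group and a unipotent character $\rho$ of its centralizer $H$. The degree is $|L_{w'}|_{p'}\,\rho(1)/|H|_{p'}$. So the count \eqref{eq:counts} for $(F,w')$ is the average over $w\in w'\W^F$ of $\sum_s\mathsf U(\Psi_s,w)$. Here $s$ runs over the $\Fq$-points of $T^\vee$ twisted by $w$, and $\Psi_s$ is the set of coroots of $G^F$ that are trivial on $s$.

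When $q\equiv1$ modulo a sufficiently divisible integer, the number of such points in $Z_{\Psi'}$ is $|\pi_0(Z_{\Psi'})^w|\det(q-w\mid F_{\Psi'})$. Moreover, $\Psi'$ consists of coroots of $G^F$ if and only if $F\subset F_{\Psi'}$. By M\"obius inversion, \eqref{eq:theta} applies with
\[
 \theta(F'',w)=\sum_{\Psi\subset\Psi',\ F_{\Psi'}=F''}\sm'_w(\Psi,\Psi')\,|\pi_0(Z_{\Psi'})^w|\det(q-w\mid F'')\,\mathsf U(\Psi,w).
\]

For the symmetry, let $\nu=|\Psi|/2$. Alvis--Curtis duality permutes the unipotent characters, and replaces a degree $D(q)$ by $q^\nu D(q^{-1})$. The substitution $q\mapsto q^{-1}$ multiplies $|H_{\Psi,w}|_{p'}$ by $\pm q^{-\nu-r}$. So it leaves $\mathsf U(\Psi,w)$ unchanged.
\end{proof}

This symmetry is the one predicted by the P=W conjecture together with the relative hard Lefschetz theorem; on P=W for reductive groups, see \cite{Su}.

\begin{corollary}
\label{cor:additive}
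In case (c), let $\mathsf n(F,w)$ be the part of the count \eqref{eq:counts} coming from nilpotent $\xi$. For every $G$,
\[
 \sum_k(-1)^k\dim\mathrm{IH}^k(\CM_G)\,q^{(\dim\CM_G-k)/2}=\frac{(-1)^c}{|\W|}\sum_{w\in\W}\sum_{F'\subset F}\sm_w(F',F)\det(1-qw\mid F')\,\mathsf n(F,w).
\]
\end{corollary}
\begin{proof}
The variety $\CM_G$ is a cone, so its intersection cohomology is pure, and the left-hand side is $\sI_G$. The numbers $\mathsf n(F,w)$ are rational functions of $q$, being finite sums over nilpotent orbits. The twisted form of $\Fa_{F''}$ has $q^{\dim F''}$ points. The Jordan decomposition of $\xi$ then shows, as in the previous proof, that \eqref{eq:theta} applies with
\[
 \theta(F'',w)=q^{\dim F''}\sum_{F\supseteq F''}\sm_w(F'',F)\,\mathsf n(F,w).\qedhere
\]
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{The character variety of \texorpdfstring{$\mathrm{SL}_2$}{SL2}}
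Theorem~\ref{thm:formula} reads
\[
 \sIE(\CM_{\mathrm{SL}_2})=\sum_{\chi\in\mathrm{Irr}(\mathrm{SL}_2(\Fq))}\Bigl(\frac{q^3-q}{\chi(1)}\Bigr)^{2g-2}+\frac{q^{2g-3}}2\Bigl((1-2q)(q-1)^{2g-1}+(q+1)^{2g-1}\Bigr).
\]
For $g=2$, the first term is $q^6+q^5+13q^4+3q^3+13q^2+1$ and the second is $-q^5+4q^4-3q^3+4q^2$. Their sum is $q^6+17q^4+17q^2+1$, in agreement with \cite{Mau}.

\subsection{Type \texorpdfstring{$B_2$}{B2}}
Take $G=\mathrm{SO}_5$ and $g=2$, and put $z=q^2+q^{-2}$. The unipotent characters in type $B_2$ have degrees $1$, $q^4$, $\frac12q(q\pm1)^2$, and $\frac12q(q^2+1)$ twice. In Corollary~\ref{cor:betti}, the contributions according to the type of $\Psi$ are
\[
\begin{array}{ll}
 \Phi^\vee\colon\ 2(z^5-2z^4-6z^3+28z^2+40z+112),\qquad&A_1\times A_1\colon\ (z-2)^2(z+2),\\[2pt]
 A_1\colon\ 6(z^2-4),&\varnothing\colon\ z.
\end{array}
\]
For the two components of the character variety taken together, we obtain the palindromic polynomial
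\[
 \sIE(\CM_{\mathrm{SO}_5})=2-4q^2-q^4+44q^6+64q^8+304q^{10}+64q^{12}+\dots+2q^{20}.
\]

In case (c), the four nilpotent orbits of $\mathfrak{so}_5$ give
\[
 \mathsf n(0,1)=q^{2g-2}+\frac{q^{4g-2}}{q^2-1}+\frac{q^{6g-4}}{q^2-1}+\frac{q^{10g-4}}{(q^2-1)(q^4-1)}.
\]
With $\tau=t^4$, Corollary~\ref{cor:additive} yields
\[
 \sum_k\dim\mathrm{IH}^k(\CM_G)\,t^k=\frac{1+\tau^{2g-2}(1-\tau^2)-\tau^{3g-3}(1+\tau)^2+\tau^{4g-3}(1+\tau+\tau^2)}{(1-\tau)(1-\tau^2)}.
\]
For $g=2$ this is $1+t^4+3t^8+2t^{12}+t^{16}$.

\subsection{Stacks that are not hyperbolic}
\label{sec:nonhyp}
Let $G$ be semisimple and $E=\Fg\oplus\Fg$. For $F\neq0$, the space $E^F$ has nonzero $G^F$-invariants, so $\Lag(G^F,E^F)=0$. Every Lagrangian cycle is therefore primitive. By Premet's description of the nilpotent commuting variety \cite{Pre}, $\Prim(G,E)$ has a basis indexed by the distinguished nilpotent orbits. Here $\dim E^\xi\geq2u(\xi)$ for all $\xi$, so the inequality in Theorem~\ref{thm:vanishing} has to be strict.

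Now let $G=\mathrm{SL}_2$ and $E=V\oplus V^*$. If $V=\CC^2$, then $\Lambda=V\cup V^*$, and the two components have the same equivariant multiplicity at the origin. So $\Prim(G,E)$ is spanned by $[V]-[V^*]$. This agrees with Proposition~\ref{prop:constant}, since $\sZ_{G,E}=(2q^2-1)/(q^2-1)$. If $V=\mathrm{Sym}^{2k}\CC^2$ with $k\geq1$, then $\sZ_{G,E}=(q^{2k}+q^3-1)/(q^2-1)$. The BPS sheaf therefore has a summand supported at the origin, however large $k$ is.

\begin{thebibliography}{99}
\bibitem{AM} M. Aguiar and S. Mahajan, \emph{Topics in hyperplane arrangements}, Math. Surveys Monogr. 226, Amer. Math. Soc., 2017.
\bibitem{BM} W. Borho and R. MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque 101--102 (1983).
\bibitem{BK} N. Bridger and M. Kamgarpour, \emph{Character stacks are PORC count}, J. Aust. Math. Soc. (2023).
\bibitem{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.
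\bibitem{Car} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.
\bibitem{CBV} W. Crawley-Boevey and M. Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. 155 (2004).
\bibitem{Dav1} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).
\bibitem{Dav2} B. Davison, \emph{BPS Lie algebras and the less perverse filtration on the preprojective CoHA}, arXiv:2007.03289.
\bibitem{Dav3} B. Davison, \emph{The integrality conjecture and the cohomology of preprojective stacks}, J. Reine Angew. Math. 804 (2023).
\bibitem{DH} B. Davison and L. Hennecart, \emph{Tautological generation of preprojective BPS cohomology}, arXiv:2611.16036.
\bibitem{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann and E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.
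\bibitem{DHS1} B. Davison, L. Hennecart and S. Schlegel Mejia, \emph{BPS Lie algebras for totally negative 2-Calabi--Yau categories and nonabelian Hodge theory for stacks}, arXiv:2212.07668.
\bibitem{DHS2} B. Davison, L. Hennecart and S. Schlegel Mejia, \emph{BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories}, arXiv:2303.12592.
\bibitem{Hau} T. Hausel, \emph{Kac's conjecture from Nakajima quiver varieties}, Invent. Math. 181 (2010).
\bibitem{HRV} T. Hausel and F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, with an appendix by N. M. Katz, Invent. Math. 174 (2008).
\bibitem{He1} L. Hennecart, \emph{Cohomological integrality for symmetric quotient stacks}, arXiv:2408.15786.
\bibitem{He2} L. Hennecart, \emph{Cohomological Mackey formula for quotient stacks}, arXiv preprint, 2025.
\bibitem{HK} L. Hennecart and T. Kinjo, \emph{The BPS decomposition theorem}, arXiv:2509.21298.
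\bibitem{JN} S. Jindal and A. Negu\c{t}, \emph{BPS Lie algebras, perverse filtrations and shuffle algebras}, arXiv:2604.00124.
\bibitem{Kin} T. Kinjo, \emph{Multiplicative dimensional reduction}, arXiv:2511.16342.
\bibitem{LRV} E. Letellier and F. Rodriguez-Villegas, \emph{E-series of character varieties of non-orientable surfaces}, Ann. Inst. Fourier 73 (2023).
\bibitem{Lun} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).
\bibitem{Lus} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. 107, Princeton Univ. Press, 1984.
\bibitem{MO} D. Maulik and A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
\bibitem{Mau} M. Mauri, \emph{Intersection cohomology of rank two character varieties of surface groups}, arXiv:2101.04628.
\bibitem{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).
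\bibitem{Park} H. Park, \emph{Shifted symplectic pushforwards}, arXiv:2406.19192.
\bibitem{Pre} A. Premet, \emph{Nilpotent commuting varieties of reductive Lie algebras}, Invent. Math. 154 (2003).
\bibitem{PW} N. Proudfoot and B. Webster, \emph{Intersection cohomology of hypertoric varieties}, J. Algebraic Geom. 16 (2007).
\bibitem{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem{Su} T. Su, \emph{The P=W conjecture for reductive groups}, arXiv:2611.39492.
\end{thebibliography}

\end{document}
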